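\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{facts}[theorem]{Facts}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\gh}{\mathfrak{h}}
\newcommand{\gS}{\mathfrak{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dt}{\operatorname{det}_3}
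\renewcommand\theenumi{\alph{enumi}}
\renewcommand\labelenumi{{\rm \theenumi)}}

\begin{document}

\begin{center}
{\Large\bf Square integrable potentials and absolutely continuous spectrum in dimension two}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip
\centerline{\bf Abstract}
\medskip

A bounded square integrable potential preserves the absolutely continuous spectrum of the Laplacian in dimension one, by a theorem of Deift and Killip, and in dimension at least three, by Cook's argument. We settle the remaining case: for every real $V\in L^2(\R^2)$, the absolutely continuous part of $-\Delta+V$ is unitarily equivalent to $-\Delta$. Our result is in fact local at infinity. If $V$ is square integrable on a half-plane and bounded elsewhere, then the absolutely continuous spectrum covers $[0,+\infty)$ with infinite multiplicity. An arbitrarily narrow sector can replace the half-plane if $V$ is nonnegative outside of it. We obtain the half-plane statement on the square lattice as well. The role of the transmission coefficient is played by the determinant of the scattering matrix compressed to an arc, which we continue to complex energies by means of Faddeev's Green function.

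\section{Introduction}

Deift and Killip proved in \cite{DK} that a potential $V\in L^2(\R)$ does not change the absolutely continuous spectrum of $-d^2/dx^2$; potentials with power decay had been treated in \cite{CK, Re}. Their proof rests on the Faddeev--Zakharov trace formula, which controls the logarithm of the transmission coefficient by $\int V^2$. Killip \cite{Ki} then found a version of the argument which is local in energy and uses regularized determinants.

In dimension $d\ge 2$, Simon \cite{Si} conjectured that the absolutely continuous spectrum of $-\Delta+V$ fills $[0,+\infty)$ as soon as $\int V^2(1+|x|)^{1-d}\,dx<\infty$. Positive results are known for classes of potentials which oscillate, have a decaying gradient, are random, or carry a typical coupling constant (\cite{LNS, De1, Pe, Bo, Sa}; see the survey \cite{De2}). The conjecture itself was recently disproved by Becker and Yang \cite{BY}.

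One may still ask whether the theorem of Deift and Killip holds as it stands, that is, for $V\in L^2(\R^d)$. For $d\ge3$ and bounded $V$ it does: $\|Ve^{it\Delta}f\|=O(t^{-d/2})$ for Schwartz functions $f$, so that the wave operators exist by Cook's criterion. In the plane this argument just fails. It requires the norms of $V$ in $L^2(\{2^j\le|x|<2^{j+1}\})$ to be summable, and they are only square summable. The limiting absorption principle does not help either: it is available for $V\in L^{3/2}(\R^2)$ \cite{IS}, but potentials in $L^2(\R^2)$ can have embedded eigenvalues \cite{IJ}. To our knowledge, the planar case has remained undecided.

We decide it here, in a stronger form. Assume that $V$ is square integrable on a sector of opening $2\theta\le\pi$, and that outside of this sector $V$ is bounded and $V\ge -c$, where $c\ge0$. Theorem \ref{main} shows that
\begin{center}
\emph{$-\Delta+V$ has absolutely continuous spectrum of infinite multiplicity\\ at almost every energy $E>c\cot^2\theta$.}
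\end{center}
All positive energies are thus reached if $c=0$ or if the sector is a half-plane. In particular, for $V\in L^2(\R^2)$ the absolutely continuous part of $-\Delta+V$ is unitarily equivalent to $-\Delta$. Theorem \ref{lattice} is the counterpart on $\Z^2$.

The difficulty in dimension two is that a slowly decaying potential scatters strongly at small angles, and the scattering matrix $S(E)$ cannot be controlled in terms of $\|V\|_2$. We therefore ignore all the scattering that takes place inside a fixed arc of momenta. Write $E=z^2+b^2$ with $b>0$ fixed, and let $T$ be the compression of $S(E)$ to the arc $\{|\xi|^2=E,\ \xi_1>0,\ |\xi_2|<b\}$. For a compactly supported potential $V$ we have
$$|\det T|\;e^{\beta/2}=\left|\frac{\dt(1+VG(z))}{\dt(1+V(-\Delta-E-i0)^{-1})}\right|,\eqno(1)$$
where $G(z)$ is Faddeev's Green function and $\beta$ is the probability of leaving the arc in the Born approximation. Three facts then come together:
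\begin{itemize}
\item the quotient in (1) is holomorphic for $\im z>0$, where it is controlled by $\|V\|_2$;
\item the integral of $\beta$ over the energy is $O(\|V\|_2^2)$, because a small deflection can only leave the arc near its end points;
\item the difference between the resolvent and the perturbed Faddeev Green function, multiplied by $\det T$, is bounded on the real axis by the spectral density.
\end{itemize}
A lower bound for the spectral density follows by subharmonicity.

The function $G(z)$, its analyticity in $z$ and its relation with compressions of the scattering matrix are due to Faddeev \cite{Fa1,Fa2}, who used them for inverse scattering; a similar structure appears in Manakov's work \cite{Ma} on the Kadomtsev--Petviashvili equation. The use of regularized determinants in a domain with sharp corners comes from \cite{Ki}, and the passage to the limit by semicontinuity of an entropy from \cite{DK, KS}.

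\medskip
Our hypotheses involve no derivative, sign or oscillation of $V$ in the sector. They cover for instance the following potentials.
\begin{enumerate}\renewcommand\labelenumi{\arabic{enumi}.}
\item Potentials bounded by $C(1+|x|)^{-\gamma}$, $\gamma>1/2$, and supported in a set which meets the annuli $\{n\le|x|<n+1\}$ in bounded area, for example a unit neighborhood of a ray.
\item Sums $\sum a_nv(x-x_n)$ of disjointly supported bumps with $\sum a_n^2<\infty$, however the centers $x_n$ are placed.
\item Any of these, added to an arbitrary bounded potential on a half-plane, such as a periodic one or a sample of a strongly disordered Anderson potential.
\end{enumerate}
We do not know whether the threshold $c\cot^2\theta$ can be removed for narrow sectors, and we make no claim about wave operators or singular spectrum.

\medskip
Here is the plan of the text.

Section 2 constructs the Green function $G(z)$ and factors it.

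Section 3 deals with real energies, and proves (1) together with the last two facts above.

Section 4 contains the estimates at complex energies.

Section 5 derives the main theorem and its lattice version.

The facts on determinants and on entropy that we need are collected in an appendix.

\begin{notation}
All potentials are real. For $V\in L^2(\R^2)+L^\infty(\R^2)$, the operator $H_V=-\Delta+V$ is selfadjoint on the Sobolev space $H^2(\R^2)$. Scalar products are antilinear in the first variable, $f\mapsto\hat f$ is the unitary Fourier transform, $w(D)$ is the Fourier multiplier with symbol $w$, and $\gS_p$ are the Schatten classes.

We identify a family $(f_1,\dots,f_N)$ in $L^2(\R^2)$ with a linear map $J:\C^N\to L^2(\R^2)$. Once $J$ is chosen, $\mu_V$ denotes the matrix valued measure $A\mapsto J^*1_A(H_V)J$, and $\mu_V'$ the density of its absolutely continuous part.
\end{notation}

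\begin{remark}\label{mult}
In a direct integral decomposition of the absolutely continuous part of $H_V$, the matrix $\mu_V'(E)$ is the Gram matrix of the components of $f_1,\dots,f_N$ at $E$. Hence this part has multiplicity at least $N$ at almost every $E$ where $\det\mu'_V(E)>0$.
\end{remark}

\section{Faddeev's Green function}\label{secG}

This section concerns the free operator only. We fix $b>0$ and put, for $\re z>0$,
$$E=z^2+b^2,\qquad y=\im z,\qquad h(\xi)=\xi_1^2+\xi_2^2 .$$
Let $\B\subset\R^2$ be a disc and $\gh=L^2(\B)$. The disc will be large enough to contain the supports of the functions we consider, and no constant will depend on it.

\subsection{The free resolvent}

For $y>0$, let $r=r(z)$ be the compression of $(H_0-E)^{-1}$ to $\gh$. Its kernel is the Hankel function $\frac i4H_0^{(1)}(\sqrt E\,|x-x'|)$. Thus $r$ extends to a holomorphic function on $\{\re z>0\}$ with values in $\gS_2(\gh)$.

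For real $z$, give the circle $\{h=E\}$ the measure $d\sigma=ds/|\nabla h|$, where $ds$ is arc length. Let $Z:\gh\to L^2(\sigma)$ send $f$ to the restriction of $\sqrt{2\pi}\,\hat f$ to this circle. The operator $Z$ is Hilbert--Schmidt and, by Stone's formula,
\begin{equation}\label{stone}
r-r^*=iZ^*Z .
\end{equation}

\subsection{Removing an arc}

Put $\kappa=\kappa(\eta)=\sqrt{E-\eta^2}$ (principal branch). Let $\Gamma=\Gamma(z)$ be the operator on $\gh$ given by convolution with
$$x\mapsto\frac i{4\pi}\int_{-b}^b e^{i(\kappa x_1+\eta x_2)}\,\frac{d\eta}{\kappa}.$$
It is an integral of rank one operators, and is holomorphic on $\{\re z>0\}$ with values in $\gS_1(\gh)$. For real $z$, let $P$ be the projection of $L^2(\sigma)$ onto the functions supported in
$$\Omega=\{\xi\ ;\ \xi_1>0,\ |\xi_2|<b\}.$$
On the arc $\Omega\cap\{h=E\}$ we have $d\sigma=d\xi_2/2\kappa(\xi_2)$, whence
\begin{equation}\label{gamma}
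\Gamma=iZ^*PZ .
\end{equation}

\begin{definition}
Faddeev's Green function is $G=G(z)=r(z)-\Gamma(z)$.
\end{definition}

For $y>0$ we set $e_z(x)=e^{izx_1}$ and
$$m_z(\xi)=\frac1{h(\xi_1+z,\xi_2)-E}=\frac1{\alpha_0(\xi)+z\,\alpha_1(\xi)},\qquad \alpha_0(\xi)=|\xi|^2-b^2,\quad\alpha_1(\xi)=2\xi_1 .$$
Note that the singularities $(0,\pm b)$ of $m_z$ do not depend on $z$. Put $w=|\alpha_0+i\alpha_1|^{-1/2}$ and $n_z=m_z/w^2$.

\begin{proposition}\label{fad}
Let $y>0$.
\begin{enumerate}
\item We have $\|n_z\|_\infty\le(1+y+|z|)/y$.
\item We have $\|w(D)f\|_2\le C(\|f\|_1+\|f\|_2)$ and $\|w(D)u\|_{\gS_6}\le C\|u\|_4$, where $u$ acts by multiplication and $C$ depends only on $b$.
\item For $f,g\in\gh$, we have $\langle f,Gg\rangle=\big\langle w(D)\overline{e_z}f,\ n_z(D)\,w(D)e_z^{-1}g\big\rangle$.
\end{enumerate}
\end{proposition}

\begin{proof}
a) Since $\alpha_0$ and $\alpha_1$ are real, $y|\alpha_1|\le|\alpha_0+z\alpha_1|$; moreover $|\alpha_0|\le|\alpha_0+z\alpha_1|+|z||\alpha_1|$.

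b) The map $(\alpha_0,\alpha_1)$ vanishes only at $(0,\pm b)$ and is a local diffeomorphism there, and $w=O(|\xi|^{-1})$ at infinity. So $w$ belongs to the weak space $L^{4,\infty}$, which is contained in $L^2+L^\infty$. This gives the first inequality. Cwikel's theorem (\cite{Cw}, \cite[Theorem 4.2]{TI}) states that the $j$-th singular value of $w(D)u$ is at most $C\|w\|_{4,\infty}\|u\|_4\,j^{-1/4}$, which gives the second one.

c) By b) we may assume that $f$ and $g$ are smooth with compact support. For $\eta\ne\pm b$ and $s\in\{0,y\}$, put
$$g_s(x_1,\eta)=\frac1{2\pi}\int_{\im\zeta=s}\frac{e^{i\zeta x_1}}{h(\zeta,\eta)-E}\,d\zeta .$$
After a Fourier transform in $x_2$, the free resolvent is the convolution in $x_1$ with $g_0$, and $e_zm_z(D)e_z^{-1}$ is the convolution with $g_y$. The poles of the integrand are $\pm\kappa$, with $\im\kappa>0$. Now $\im\kappa$ is a strictly increasing function of $|\eta|$, equal to $y$ when $|\eta|=b$. By the residue theorem, $g_0-g_y$ is $0$ for $|\eta|>b$ and $ie^{i\kappa x_1}/2\kappa$ for $|\eta|<b$. This is the partial Fourier transform of the kernel of $\Gamma$.
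\end{proof}

\section{Scattering through an arc}\label{secT}

We now introduce potentials, and examine what happens at real energies.

Let $Q$ be a bounded potential supported in $\B$. For $y>0$ the operator $1+Qr$ is invertible, and
$$R_Q=r(1+Qr)^{-1}$$
is the compression of $(H_Q-E)^{-1}$ to $\gh$. By the analytic Fredholm theorem, $R_Q$ is meromorphic on $\{\re z>0\}$.

Throughout the section, $U$ and $W$ are bounded potentials supported in $\B$, we put $V=U+W$, and $J=(f_1,\dots,f_N)$ is a family in $\gh$. Later on, $U$ will be the square integrable part of the potential and $W$ the part outside the sector. Where the inverses exist, we set
\begin{equation}\label{defF}
J'=(1-WR_V)J,\qquad F=J^*\big(R_U-G(1+UG)^{-1}\big)J',\qquad \tau=\frac{\dt(1+UG)}{\dt(1+Ur)} .
\end{equation}
Thus $F$ is an $N\times N$ matrix. As $1-WR_V=(1+Ur)(1+Vr)^{-1}$, we have
\begin{equation}\label{Jp}
(1+Ur)^{-1}J'=(1+Vr)^{-1}J,\qquad R_UJ'=R_VJ .
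\end{equation}

\subsection{The transmission operator}

For real $z$, put $M=ZUZ^*$ and $\beta=\beta(E)=\|(1-P)MP\|_{\gS_2}^2$. If $1+Ur$ is invertible, put
$$t=(1+Ur)^{-1}U=U(1+rU)^{-1},\qquad S=1-iZtZ^* .$$
This is the scattering matrix of $U$. Let $T$ be the operator $PSP$ acting on the range of $P$.

\begin{proposition}\label{real}
Let $z>0$ be such that $1+Ur$, $1+Vr$ and $1+UG$ are invertible.
\begin{enumerate}
\item The operator $T$ is an invertible contraction, and $T-1$ is of trace class.
\item We have $|\tau|=|\det T|\,e^{\beta/2}$.
\item We have $|\det T\,\det F|^2\le(2\pi)^{2N}\det\mu_U'(E)\,\det\mu'_V(E)$.
\end{enumerate}
\end{proposition}

\begin{proof}
a) By (\ref{stone}), $t^*-t=t^*(r-r^*)t=it^*Z^*Zt$. It follows that $S^*S=1$, so $T$ is a contraction. As $Z$ is Hilbert--Schmidt, $T-1$ is of trace class. By (\ref{gamma}),
\begin{equation}\label{fact}
1+UG=(1+Ur)(1-t\Gamma),\qquad PZ(1-t\Gamma)=TPZ,\qquad\det(1-t\Gamma)=\det T .
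\end{equation}
Hence $\det T\ne0$.

b) By (\ref{fact}) and Facts \ref{dets}.c),
$$\tau=\det T\;\exp\Big(\Tr U\Gamma+\tfrac12\Tr (U\Gamma)^2-\Tr UrU\Gamma\Big).$$
The first trace is $i\Tr PMP$, which is purely imaginary. The second one is $-\|PMP\|_{\gS_2}^2$. The third one is $i\Tr PZUrUZ^*P$, and by (\ref{stone}) its real part is $-\frac12\|MP\|^2_{\gS_2}$. The real part of the exponent is therefore $\frac12(\|MP\|^2_{\gS_2}-\|PMP\|^2_{\gS_2})=\beta/2$.

c) For $Q\in\{U,V\}$, put $Z_Q^+=Z(1+Qr)^{-1}$ and $Z_Q^-=Z(1+Qr^*)^{-1}$. From (\ref{stone}) we get $R_Q-R_Q^*=i(Z_Q^\pm)^*Z_Q^\pm$ for both signs. Stone's formula then gives
\begin{equation}\label{dens}
(Z_Q^\pm J)^*(Z_Q^\pm J)=2\pi\mu_Q'(E).
\end{equation}
On the other hand, using (\ref{fact}),
$$R_U-G(1+UG)^{-1}=(1+rU)^{-1}\,\Gamma\,(1+UG)^{-1}=i(Z_U^-)^*PT^{-1}PZ_U^+ .$$
By (\ref{Jp}), $Z_U^+J'=Z_V^+J$. Hence $F=i(PZ_U^-J)^*\,T^{-1}\,(PZ_V^+J)$, and we conclude by (\ref{dens}) and Lemma \ref{minor}.
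\end{proof}

\subsection{The second order term}

\begin{lemma}\label{born}
For every compact interval $I\subset(b^2,+\infty)$ there is $C$, depending only on $b$ and $I$, such that $\int_I\beta(E)\,dE\le C\|U\|_2^2$.
\end{lemma}

\begin{proof}
The kernel of $M$ with respect to $\sigma$ is $\hat U(\xi'-\xi)$. By the coarea formula,
$$\int_I\beta\,dE=\int|\hat U(q)|^2\rho(q)\,dq,\qquad\rho(q)=\int\delta\big(h(\xi+q)-h(\xi)\big)\,d\xi,$$
where the last integral runs over the points $\xi\in\Omega$ such that $h(\xi)\in I$ and $\xi+q\notin\Omega$. We show that $\rho$ is bounded. Let $q_0>0$ be small.

The pairs $(\xi,q)$ with $|q|\ge q_0$ and $h(\xi)=h(\xi+q)\in I$ form a compact set. On this set $\nabla h(\xi+q)\ne\nabla h(\xi)$, because $\nabla h$ is injective on each level curve. By the implicit function theorem, $\rho$ is bounded on $\{|q|\ge q_0\}$.

Let now $0<|q|<q_0$. If $\xi$ contributes to $\rho(q)$, then $\xi$ and $\xi+q$ lie on the same level curve, on either side of an end point of the arc. In particular $b-|q|\le|\xi_2|<b$. Near these end points the level curves are graphs over $\xi_2$, and the function $\partial_1h=2(E-\xi_2^2)^{1/2}$ has a nonzero derivative along them. Therefore
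$$|\partial_1h(\xi+q)-\partial_1h(\xi)|\ge|q|/C .$$
For given $q$ and $\xi_2$, at most one value of $\xi_1$ contributes. Integrating first in $\xi_1$, we find $\rho(q)\le2|q|\cdot C/|q|$.
\end{proof}

\section{Estimates at complex energies}\label{secC}

The aim of this section is to control $\tau\det F$ for $y>0$, uniformly in the supports of the potentials.

We fix $0<\theta\le\pi/2$, numbers $c,c_1\ge0$ and an energy $E_0>c\cot^2\theta$. Let
$$\Sigma=\{x\in\R^2\ ;\ x_1>|x|\cos\theta\}.$$
The condition on $E_0$ means that $\cos\theta\,\sqrt{E_0+c}<\sqrt{E_0}$. We can therefore choose $b>0$ small, $a>\cos\theta$ and $s>\sqrt{E_0+c}$ such that
\begin{equation}\label{choice}
as<z_*,\qquad\hbox{where } z_*=\sqrt{E_0-b^2}.
\end{equation}
We also fix a family $J$ in $C_c^\infty(\R^2)$. Constants denoted by $C$ may depend on all these data, but not on $U$, $W$, $z$, nor on the numbers $\varepsilon$ and $\ell$ below.

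\begin{definition}
A pair of potentials $(U,W)$ is \emph{$(\varepsilon,\ell)$-admissible} if $\|U\|_2\le\varepsilon$, $-c\le W\le c_1$, and $W$ vanishes on $\Sigma$ and on $\{|x|\le\ell\}$.
\end{definition}

\subsection{The potential outside the sector}

The next lemma is a Combes--Thomas estimate \cite{CT}. It is the only place where the threshold $c\cot^2\theta$ appears.

\begin{lemma}\label{ct}
There are $\varepsilon_0,\delta>0$ and a disc $\cO$ centered at $z_*$, of radius less than $\min(1,z_*)$, which do not depend on $J$ and have the following property. If $(U,W)$ is $(\varepsilon_0,\ell)$-admissible, $V=U+W$, $z\in\cO$ and $y>0$, then
$$\big\|e_z^{-1}W(H_V-E)^{-1}f_j\big\|_p\le C\,y^{-2}e^{-\delta y\ell}\qquad(p=1,2;\ 1\le j\le N).$$
\end{lemma}

\begin{proof}
Put $\lambda=ay$, $\varphi(x)=\lambda\min(|x|,n)$, $g=e^\varphi f_j$ and $\psi=e^{\varphi}(H_V-E)^{-1}f_j\in H^1$. Testing the equation $(H_V-E)e^{-\varphi}\psi=f_j$ against $e^\varphi\psi$ gives
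$$\|\nabla\psi\|_2^2+\int(V-E-|\nabla\varphi|^2)|\psi|^2+2i\im\int\overline\psi\,\nabla\varphi\cdot\nabla\psi=\langle\psi,g\rangle .$$
By the Sobolev inequality, $\int|U||\psi|^2\le C\|U\|_2(\|\psi\|_2^2+\|\nabla\psi\|_2^2)$. Recall that $W\ge-c$ and $s^2>E_0+c$. If $\varepsilon_0$ and $\cO$ are small enough, the real part of our identity yields $\|\nabla\psi\|_2^2\le s^2\|\psi\|_2^2+2\|\psi\|_2\|g\|_2$, whence
$$\|\nabla\psi\|_2\le s\|\psi\|_2+\|g\|_2/s .$$
The imaginary part yields $2y\re z\,\|\psi\|_2\le2\lambda\|\nabla\psi\|_2+\|g\|_2$. It follows that
$$2y(\re z-as)\|\psi\|_2\le(1+2\lambda/s)\|g\|_2 .$$
By (\ref{choice}) we may assume that $\re z-as$ is bounded below on $\cO$ by a positive constant. Letting $n\to\infty$, we obtain $\|e^{ay|x|}(H_V-E)^{-1}f_j\|_2\le C/y$.

Put $\delta=(a-\cos\theta)/2$. Where $W\ne0$, we have $|x|>\ell$ and $x_1\le|x|\cos\theta$, so that
$$|e_z^{-1}(x)|=e^{yx_1}\le e^{ay|x|}\,e^{-\delta y\ell}\,e^{-\delta y|x|}.$$
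The last factor is at most $1$ and its $L^2$ norm is $C/y$. Both estimates follow.
\end{proof}

We decrease $\varepsilon_0$ so that $\|U(H_0+1)^{-1}\|_{\gS_2}\le1/2$ whenever $\|U\|_2\le\varepsilon_0$. This is possible since that norm is a constant multiple of $\|U\|_2$.

\subsection{A holomorphic function}

\begin{proposition}\label{cplx}
Let $\varepsilon\le\varepsilon_0$ and let $(U,W)$ be an $(\varepsilon,\ell)$-admissible pair of bounded potentials with compact support. There is a meromorphic function $\Phi$ on $\cO$, holomorphic for $y>0$, which equals $\tau\det F$ wherever the inverses in (\ref{defF}) exist. Moreover:
\begin{enumerate}
\item We have $\log|\Phi(z)|\le Cy^{-9}$ for $z\in\cO$ with $y>0$.
\item Fix $z_0\in\cO$ with $\im z_0>0$. As $\varepsilon\to0$ and $\ell\to\infty$, the operator $1+UG(z_0)$ becomes invertible and $\Phi(z_0)\to\det\big(J^*\Gamma(z_0)J\big)$, uniformly in $(U,W)$.
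\end{enumerate}
\end{proposition}

\begin{proof}
Write $U=uv$ with $u=|U|^{1/2}$ and $v=u\operatorname{sgn}U$, and put
$$K=e_z^{-1}vGu\,e_z,\qquad X=J^*Gu\,e_z,\qquad Y=e_z^{-1}vGJ',\qquad F_0=J^*R_VJ-J^*GJ' .$$
We have $\dt(1+UG)=\dt(1+K)$ and $G(1+UG)^{-1}=G-Gu(1+vGu)^{-1}vG$. Together with (\ref{Jp}), this gives $F=F_0+X(1+K)^{-1}Y$. With the notation of Lemma \ref{border}, we may thus define
$$\Phi=\frac{\cD(K,X,Y,F_0)}{\dt(1+Ur)} .$$
This function is meromorphic. It is holomorphic for $y>0$, since $1+Ur$ and $1+Vr$ are invertible there.

a) By Proposition \ref{fad}.b) and Lemma \ref{ct},
$$\|w(D)\overline{e_z}J\|+\|w(D)e_z^{-1}J\|\le C,\qquad\|w(D)e_z^{-1}(J'-J)\|\le Cy^{-2}e^{-\delta y\ell},$$
and the norms of $w(D)u$ and $w(D)v$ in $\gS_6$ are at most $C\varepsilon^{1/2}$. By Proposition \ref{fad}.a) and c), we deduce that
\begin{equation}\label{bounds}
\begin{gathered}
\|K\|_{\gS_3}\le C\varepsilon y^{-1},\qquad\|X\|\le C\varepsilon^{1/2}y^{-1},\qquad\|Y\|\le C\varepsilon^{1/2}y^{-3},\\
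\|J^*GJ\|\le Cy^{-1},\qquad\|J^*G(J'-J)\|\le Cy^{-3}e^{-\delta y\ell}.
\end{gathered}
\end{equation}
As $\|J^*R_VJ\|\le C/y$, Lemma \ref{border} shows that $\log|\cD(K,X,Y,F_0)|\le Cy^{-9}$.

We turn to the denominator, which equals $\dt(1+A)$ with $A=U(H_0-E)^{-1}$ acting on $L^2(\R^2)$. For $0\le\nu\le1$, we have
$$A(1+\nu A)^{-1}=U(H_{\nu U}-E)^{-1}=U(H_0+1)^{-1}\big(1+\nu U(H_0+1)^{-1}\big)^{-1}(H_{\nu U}+1)(H_{\nu U}-E)^{-1}.$$
The Hilbert--Schmidt norm of this operator is at most $C\varepsilon/y$. By Facts \ref{dets}.b),
\begin{equation}\label{denom}
\big|\log\dt(1+Ur)\big|\le C\varepsilon^3y^{-3}.
\end{equation}
This proves a).

b) At $z_0$, the estimates (\ref{bounds}) and (\ref{denom}) show that $K$, $X$, $Y$ and $J^*G(J'-J)$ tend to $0$ and that $\dt(1+Ur)$ tends to $1$. Furthermore,
$$\|J^*(R_V-r)J\|\le C\|V(H_0-E)^{-1}J\|\le C\varepsilon+C\big\|1_{\{|x|>\ell\}}(H_0-E)^{-1}J\big\|\longrightarrow0 ,$$
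where $C$ now depends on $z_0$. Hence $F\to J^*(r-G)J=J^*\Gamma J$ and $\tau\to1$.
\end{proof}

\section{Absolutely continuous spectrum}\label{secM}

We are ready to draw the spectral consequences. We proceed in three steps:
\begin{itemize}
\item we bound the entropy of the spectral measure from below, for admissible pairs;
\item we reduce the general case to that of admissible pairs;
\item we carry the argument over to the square lattice.
\end{itemize}

\subsection{The entropy inequality}

We keep the data of section \ref{secC}. Choose real points $z_-<z_*<z_+$ in $\cO$ and put $I=[z_-^2+b^2,z_+^2+b^2]$. This is a neighborhood of $E_0$.

\begin{proposition}\label{entropy}
For every $N$ there are a family $J=(f_1,\dots,f_N)$, numbers $\varepsilon,\ell>0$ and a continuous function $\phi\ge0$ supported in $I$ and positive in its interior, such that
$$\int_I\log\det\mu'_{U+W}(E)\ \phi(E)\,dE>-\infty$$
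for every $(\varepsilon,\ell)$-admissible pair $(U,W)$.
\end{proposition}

\begin{proof}
Consider the lens
$$\cL=\Big\{z\ ;\ 0<\arg\frac{z-z_-}{z_+-z}<\frac\pi{10}\Big\}.$$
Its closure lies in $\cO$, and its boundary consists of $[z_-,z_+]$ and of a circular arc $\gamma$.

Take $f\in C_c^\infty(\R^2)$ such that $\hat f(z_*,b)\ne0$, and put $f_j(x)=f(x_1,x_2-j)$. The functions $\hat f_j=e^{-ij\xi_2}\hat f$ are linearly independent on the arc $\Omega\cap\{h=E_0\}$. By (\ref{gamma}), the matrix $J^*\Gamma(z_*)J$ is invertible. By continuity, there is $z_0\in\cL$ such that $d_0=|\det J^*\Gamma(z_0)J|>0$. Using Proposition \ref{cplx}.b), we choose $\varepsilon\le\varepsilon_0$ and $\ell$ so that $|\Phi(z_0)|\ge d_0/2$ and $1+UG(z_0)$ is invertible for all the pairs considered there.

Let $\omega$ be the harmonic measure of $\cL$ at $z_0$. The map $z\mapsto\big((z-z_-)/(z_+-z)\big)^{10}$ sends $\cL$ conformally onto the upper half-plane. So $\omega$ has a continuous density, which is positive except at $z_\pm$ and is $O(|z-z_\pm|^9)$ near these points. It follows that $\int_\gamma y^{-9}\,d\omega<\infty$. The image under $z\mapsto E$ of the restriction of $\omega$ to $[z_-,z_+]$ is of the form $\phi(E)\,dE$, with $\phi$ as in the statement.

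Assume first that $U$ and $W$ are bounded with compact support. We have
\begin{equation}\label{sub}
\log|\Phi(z_0)|\le\int_{\partial\cL}\log|\Phi|\,d\omega .
\end{equation}
Indeed, let $p_1,\dots,p_m$ be the poles of $\Phi$ in $[z_-,z_+]$, repeated according to their order. For $\nu>0$, the function $\Phi(z)\prod_k\frac{z-p_k}{z-p_k+i\nu}$ is holomorphic near $\overline\cL$ and bounded there by $|\Phi|$. We apply the mean value inequality to its logarithm and let $\nu\to0$.

By the analytic Fredholm theorem, Proposition \ref{real} applies at all but finitely many points of $[z_-,z_+]$. At those points,
$$2\log|\Phi|\le\beta+\log\det\mu'_U+\log\det\mu'_V+2N\log2\pi ,\qquad V=U+W.$$
The integral of $\beta\phi$ is at most $C$ by Lemma \ref{born}. Since $\log\det\mu_U'\le\Tr\mu'_U$ and $\int\Tr\mu_U'\le\sum\|f_j\|_2^2$, the integral of $\phi\log\det\mu'_U$ is at most $C$ too. The contribution of $\gamma$ to (\ref{sub}) is at most $C$ by Proposition \ref{cplx}.a). Therefore
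\begin{equation}\label{unif}
\int_I\log\det\mu_V'\ \phi\,dE\ge2\log(d_0/2)-C .
\end{equation}

For a general admissible pair, put $U_n=U1_{\{|x|\le n,\ |U|\le n\}}$ and $W_n=W1_{\{|x|\le n\}}$. These pairs are admissible, and $(U_n+W_n)\psi\to V\psi$ in $L^2$ for every $\psi\in H^2$. Hence $H_{U_n+W_n}\to H_V$ in the strong resolvent sense, and $\mu_{U_n+W_n}\to\mu_V$ weakly. By Lemma \ref{usc}, the inequality (\ref{unif}) passes to the limit.
\end{proof}

\begin{remark}
The same argument applies to $\tau$ in place of $\Phi$. By (\ref{bounds}), (\ref{denom}) and Facts \ref{dets}, we have $\log|\tau|\le C\|U\|_2^3\,y^{-3}$ on $\gamma$ and $\log|\tau(z_0)|\ge-C\|U\|_2^3$. For bounded, compactly supported $U$ with $\|U\|_2$ small, we obtain
$$0\le\int_I\log\frac1{|\det T|}\ \phi\,dE\le C\|U\|_2^2 .$$
This is a planar substitute for the Faddeev--Zakharov inequality.
\end{remark}

\subsection{Potentials which are square integrable on a sector}

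\begin{theorem}\label{main}
Let $V=U+W$, where $U\in L^2(\R^2)$, $W\in L^\infty(\R^2)$, and $W$ vanishes on a sector of opening $2\theta$, with $0<\theta\le\pi/2$. Put
$$c_\infty=\lim_{\ell\to\infty}\|\min(W,0)\|_{L^\infty(\{|x|>\ell\})}.$$
Then the absolutely continuous part of $-\Delta+V$ has infinite multiplicity at almost every energy $E>c_\infty\cot^2\theta$.
\end{theorem}

\begin{proof}
After a rigid motion, the sector is $\Sigma$. Let $E_0>c_\infty\cot^2\theta$. Choose $c>c_\infty$ such that $E_0>c\cot^2\theta$, and put $c_1=\|W\|_\infty$. These data determine a neighborhood $I$ of $E_0$ as above.

Let $N\ge1$, and let $J$, $\varepsilon$, $\ell$ be given by Proposition \ref{entropy}. For $n$ large, the pair $(U1_{\{|x|>n\}},W1_{\{|x|>n\}})$ is $(\varepsilon,\ell)$-admissible. Put $\widetilde V=V1_{\{|x|>n\}}$. By Proposition \ref{entropy} and Remark \ref{mult}, the absolutely continuous part of $H_{\widetilde V}$ has multiplicity at least $N$ almost everywhere on $I$.

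The function $V-\widetilde V$ is integrable, so $|V-\widetilde V|^{1/2}(H_0+1)^{-1}$ is Hilbert--Schmidt. Since $H_V$ and $H_{\widetilde V}$ both have domain $H^2$, the difference of their resolvents is of trace class. By the Birman--Kuroda theorem \cite[Theorem XI.9]{RS}, their absolutely continuous parts are unitarily equivalent. As $N$ and $E_0$ are arbitrary, the theorem is proved.
\end{proof}

\begin{corollary}
For every real $V\in L^2(\R^2)$, the absolutely continuous part of $-\Delta+V$ is unitarily equivalent to $-\Delta$.
\end{corollary}

\begin{proof}
The perturbation is relatively compact, so the negative spectrum is discrete. On $(0,+\infty)$ we apply Theorem \ref{main} with $W=0$.
\end{proof}

\subsection{The square lattice}

On $\ell^2(\Z^2)$, let $(H_0\psi)(n)=-\sum_{|m-n|=1}\psi(m)$. This operator is absolutely continuous, of infinite multiplicity on $[-4,4]$.

\begin{theorem}\label{lattice}
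Let $V$ be a bounded real function on $\Z^2$ such that $\sum_{n_1+n_2>0}V(n)^2<\infty$. Then the absolutely continuous part of $H_0+V$ has infinite multiplicity almost everywhere on $[-4,4]$. If $V\in\ell^2(\Z^2)$, this part is unitarily equivalent to $H_0$.
\end{theorem}

\begin{proof}
We use the coordinates $x_1=n_1+n_2$, $x_2=n_1-n_2$. The symbol of $H_0$ becomes
$$h(\xi)=-4\cos\xi_1\cos\xi_2 ,$$
on the dual torus, which has fundamental domain $|\xi_1|\le\pi$, $|\xi_2|\le\pi/2$. Fix $E_0\in(-4,4)\setminus\{0\}$ and $b\in(0,\pi/2)$ with $|E_0|<4\cos b$. We now parametrize the energy by $E=-4\cos z\cos b$, where $z$ stays in a small disc $\cO$ around the point $z_*\in(0,\pi)$ corresponding to $E_0$. Note that $z_*\ne\pi/2$ and $E'(z_*)>0$. We take $\theta=\pi/2$, $c=c_1=\|V\|_\infty$, $\Omega=\{0<\xi_1<\pi,\ |\xi_2|<b\}$, and a finite set for $\B$. We go through the places where the form of $H_0$ was used.

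\smallskip
\emph{The Green function.} Since $E_0$ is a regular value of the real analytic function $h$, the matrix elements of $r$ are Cauchy transforms of densities which are analytic near $E_0$. So $r$ extends holomorphically to $\cO$, and (\ref{stone}) holds with the same definition of $Z$. Define $\kappa$ by $h(\kappa,\eta)=E$ and $0<\re\kappa<\pi$, and let $\Gamma$ be the convolution with
$$x\mapsto\frac i{4\pi}\int_{-b}^be^{i(\kappa x_1+\eta x_2)}\frac{d\eta}{\sin\kappa\,\cos\eta}.$$
It is holomorphic in $z$ and satisfies (\ref{gamma}). We have $\cos\kappa=\cos z\cos b/\cos\eta$, and the cosine maps horizontal lines to confocal ellipses. Hence, for $y>0$, $\im\kappa$ is again a strictly increasing function of $|\eta|$, equal to $y$ at $|\eta|=b$. The shift of contour in Proposition \ref{fad}.c), performed over one period, gives the same formula with
$$m_z^{-1}=-4\cos z\,(\alpha_0+\alpha_1\tan z),\qquad\alpha_0=\cos\xi_1\cos\xi_2-\cos b,\qquad\alpha_1=-\sin\xi_1\cos\xi_2 .$$
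The map $(\alpha_0,\alpha_1)$ vanishes only at $(0,\pm b)$ and is a local diffeomorphism there. Moreover $\im\tan z$ is comparable to $y$. Thus $w=|\alpha_0+i\alpha_1|^{-1/2}$ is in $L^{4,\infty}$ and $\|n_z\|_\infty\le C/y$.

\smallskip
\emph{Cwikel's inequality.} We deduce it from the continuous one, in the original coordinates. Let $\mathcal I:\ell^2(\Z^2)\to L^2(\R^2)$ be the isometry which extends $\hat\psi$ by zero outside of $[-\pi,\pi]^2$. Let $\mathcal E:L^2(\R^2)\to\ell^2(\Z^2)$ be the contraction given by averaging over the unit squares centered at lattice points, and let $\tilde u$ be the step function equal to $u(n)$ on the square centered at $n$. Put $\tilde w=w\prod_j\frac{\xi_j/2}{\sin(\xi_j/2)}$ on $[-\pi,\pi]^2$ and $\tilde w=0$ elsewhere. Then $u\,w(D)=\mathcal E\,\tilde u\,\tilde w(D)\,\mathcal I$, and Proposition \ref{fad}.b) follows.

\smallskip
\emph{The second order term.} On the curve $\{h=E\}$, we have
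$$\partial_1h=4\sin\xi_1\cos\xi_2=\pm(16\cos^2\xi_2-E^2)^{1/2},\qquad\partial_2h=-E\tan\xi_2 .$$
As $E\ne0$, the gradient is injective on this curve. Near the end points $(z,\pm b)$ of the arc, the curve is a graph over $\xi_2$ and $\partial_1h$ has a nonzero derivative along it. Finally $h(\xi+q)-h(\xi)$ is a trigonometric polynomial of degree one in $\xi_1$, so it has at most two simple roots. The proof of Lemma \ref{born} applies.

\smallskip
\emph{Complex energies.} If $\varphi$ is Lipschitz with constant $\lambda\le1$, then $\|e^\varphi H_0e^{-\varphi}-H_0\|\le C\lambda$. For $a>0$ small enough, a Neumann series gives $\|e^{ay|x|}(H_0+V-E)^{-1}f\|_2\le C/y$ for every finitely supported $f$. Since $\cos\theta=0$, Lemma \ref{ct} follows as before, with no condition on $c$. Also $\|U(H_0+\nu U-E)^{-1}\|_{\gS_2}\le C\|U\|_2/y$, which gives (\ref{denom}).

\smallskip
Propositions \ref{real}, \ref{cplx} and \ref{entropy} now hold with the same proofs; for $f_j$ we take the Dirac mass at $x=(0,2j)$. Replacing $V$ by zero on a finite set is a perturbation of finite rank, so we conclude as in Theorem \ref{main}. If $V\in\ell^2$, then $V$ is compact and the essential spectrum is $[-4,4]$.
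\end{proof}

\section{Appendix: determinants and entropy}

The statements below are standard, or are easy variants of standard ones. For regularized determinants we refer to \cite[Chapter 9]{TI}.

\begin{facts}\label{dets}
The function $K\mapsto\dt(1+K)$ is the continuous extension to $\gS_3$ of
$$K\mapsto\det(1+K)\exp\big(-\Tr K+\tfrac12\Tr K^2\big),\qquad K\in\gS_1 .$$
\begin{enumerate}
\item It is holomorphic, vanishes exactly when $1+K$ is not invertible, and satisfies $|\dt(1+K)|\le\exp(C\|K\|^3_{\gS_3})$. We have $\dt(1+AB)=\dt(1+BA)$ when both products are in $\gS_3$.
\item If $1+\nu K$ is invertible for $0\le\nu\le1$, a logarithm of $\dt(1+K)$ is given by $\int_0^1\nu^2\Tr\big(K^3(1+\nu K)^{-1}\big)\,d\nu$.
\item If $K\in\gS_2$, $K'\in\gS_1$ and $1+K$ is invertible, then
$$\frac{\dt(1+K-K')}{\dt(1+K)}=\det\big(1-(1+K)^{-1}K'\big)\exp\big(\Tr K'+\tfrac12\Tr K'^2-\Tr KK'\big).$$
\end{enumerate}
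The formulas in b) and c) are immediate when $K$ is of trace class, and extend by continuity.
\end{facts}

\begin{lemma}\label{border}
There is a holomorphic function $\cD$ of $K\in\gS_3(\gh)$, $X:\gh\to\C^N$, $Y:\C^N\to\gh$ and $F_0\in M_N(\C)$ such that
$$\cD(K,X,Y,F_0)=\dt(1+K)\,\det\big(F_0+X(1+K)^{-1}Y\big)$$
whenever $1+K$ is invertible. It satisfies $\log|\cD|\le C_N\big(1+\|K\|_{\gS_3}+\|X\|+\|Y\|+\|F_0\|\big)^3$.
\end{lemma}

\begin{proof}
Put $\mathbb K=\begin{pmatrix}K&-Y\\X&F_0-1\end{pmatrix}$ and
$$\cD=\dt(1+\mathbb K)\exp\big(\Tr(F_0-1)-\tfrac12\Tr(F_0-1)^2+\Tr XY\big).$$
For $K\in\gS_1$, the identity is Schur's formula for $\det(1+\mathbb K)$; it extends by continuity. The bound comes from Facts \ref{dets}.a).
\end{proof}

\begin{lemma}\label{minor}
Let $T$ be an invertible contraction of a Hilbert space $\mathcal H$ such that $T-1\in\gS_1$, and let $A,B:\C^N\to\mathcal H$. Then $|\det T\,\det(A^*T^{-1}B)|^2\le\det(A^*A)\det(B^*B)$.
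\end{lemma}

\begin{proof}
The eigenvalues of $|T|^{-1}$ are at least $1$, and their product is $|\det T|^{-1}$. So the exterior power $\Lambda^N(T^{-1})$ has norm at most $|\det T|^{-1}$. Moreover $\|\Lambda^NA\|^2=\det(A^*A)$, and the same holds for $B$.
\end{proof}

\begin{lemma}[cf. \cite{KS}]\label{usc}
Let $\mu_n\to\mu$ be a weakly convergent sequence of finite positive $M_N(\C)$-valued measures on $\R$. Let $\phi\ge0$ be continuous, supported in a compact interval $I$ and positive in its interior. Then
$$\limsup_{n\to\infty}\int_I\log\det\mu_n'\ \phi\,dE\le\int_I\log\det\mu'\ \phi\,dE .$$
\end{lemma}

\begin{proof}
Divide $I$ into finitely many intervals $I_k$, at points which are not atoms of $\mu$. Let $A$ be the step function equal to $\int_{I_k}\phi\,d\mu\big/\int_{I_k}\phi\,dE$ on $I_k$, and define $A_n$ in the same way from $\mu_n$. Since $\log\det$ is concave and increasing on positive matrices, Jensen's inequality gives $\int\log\det\mu'_n\ \phi\le\int\log\det A_n\ \phi$. As $A_n\to A$, the left hand side of the statement is at most $\int\log\det A\ \phi$.

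We now let the mesh of the subdivision tend to $0$. By Lebesgue's differentiation theorem, $A\to\mu'$ almost everywhere. The positive parts of $\log\det A$ are uniformly integrable with respect to $\phi\,dE$, because they are bounded by $N\log(1+\Tr A)$ and $\int\Tr A\ \phi\,dE=\int\phi\,d\Tr\mu$. We conclude by applying Fatou's lemma to the negative parts.
\end{proof}

\end{document}
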